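\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sm}{\mathcal S}
\newcommand{\En}{\mathcal E}
\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\paral}{/\!/}
\newcommand{\Cyl}{\mathrm{Cyl}}
\DeclareMathOperator{\Dom}{Dom}

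\title{Essential self-adjointness and uniqueness\\ of the Sobolev calculus on path spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the smooth cylindrical functions form a core for the
Ornstein--Uhlenbeck operator on the based path space of a compact manifold, in
$L^p$ for every $1\le p<\infty$. In particular the operator is essentially
self-adjoint and Markov unique. The diffusion measure may be degenerate and the
metric connection is arbitrary. The weak and strong first order Sobolev spaces
are shown to coincide for $1<p<\infty$. The main step is that conditioning on
the solution of a stochastic differential equation loses no Malliavin
derivatives on sets where a rough path norm is bounded. For Brownian motion
with the Levi-Civita connection it also preserves $\D^{2,1}$ globally.
\end{abstract}

\section{Introduction}

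Differentiation along the Bismut tangent spaces gives the path space
$\C_{x_0}M$ of a compact manifold a closable derivative $d$ and an
Ornstein--Uhlenbeck operator $d^*d$. Both are first defined on the space $\Cyl$
of smooth cylindrical functions. For Brownian motion measure the associated
diffusion was constructed by Driver and R\"ockner \cite{DR}. It is natural to
ask whether these initial data determine the calculus. Is $d^*d$ essentially
self-adjoint on $\Cyl$? Is it at least Markov unique, in the sense of Eberle
\cite{Eberle}? Does every weakly differentiable function lie in the domain of
the closure of $d$? Self-adjointness results are known for path and loop groups
and for submanifolds of Wiener space, see Acosta \cite{Acosta} and Aida
\cite{Aida93,Aida95}. They do not cover a connection with curvature.

The closest earlier work is that of Elworthy and Li \cite{EL,EL2}, who use the
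It\^o map $\I$ of a stochastic differential equation in place of a chart. Under
a boundedness hypothesis on damped parallel translation, their Condition
$(M_0)$, they show that Markov uniqueness, the equality $W^{2,1}=\D^{2,1}$ on
path space, and the equality $\I^*[\D^{2,1}]=\D^{2,1}_{\F^{x_0}}$ are
equivalent \cite[Theorem 6.9]{EL}. They prove these statements when the
equation has no redundant noise, which forces the connection to be flat, and
leave them open otherwise. They also ask whether conditioning on $\I$ preserves
$\D^{2,1}$, see \cite[Remark 7.9]{EL} and \cite[Problem 2]{EL2}. We know of no
later solution of these problems or of the self-adjointness problem.

Here we work in the full generality of \cite{EL}, without Condition $(M_0)$.
The main result, Theorem \ref{th:core}, is that
\[
 \Cyl \text{ is a core for } d^*d \text{ in } L^p,\qquad 1\le p<\infty .
\]
It applies both to the damped operator of \cite{EL} and to the operator of
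\cite{DR}. Theorem \ref{th:weak} shows that weak and strong first order Sobolev
spaces agree for $1<p<\infty$. Hence the closure of $d$ is the same for all
initial domains between $\Cyl$ and $BC^1$. Theorem \ref{th:global} answers the
question on conditioning positively when the adjoint connection is metric,
which includes the setting of \cite{EL2}.

The proof rests on two observations. Conditioning on $\I$ inserts a projection
$P_t$ at each level of an iterated It\^o integral. The derivative of a
projection is off-diagonal, and so differentiating $k$ of them costs a factor
$\sqrt k$ rather than $k$. Moreover $P_t$ depends only on the past, so this
cost becomes relatively small when later times are given much larger weight
than earlier ones. The conditional expectation then almost commutes with a
weighted number operator, and an energy argument gives elliptic regularity.

Sections \ref{se:basic} and \ref{se:smooth} set up the calculus. Section
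\ref{se:cutoff} constructs cut-off functions with bounded derivatives. The
estimates just described are in section \ref{se:cond}, and they yield local
Meyer inequalities in section \ref{se:reg}. The three theorems are proved in
the last three sections. The use of It\^o maps and of filtering comes from
\cite{ELL,EL}. The formula for differentiating an adapted rotation belongs to
the theory of tangent processes of Cruzeiro and Malliavin \cite{CM}.
Localisation by rough path norms has been used by Aida \cite{Aida04} and Inahama
\cite{Inahama}, among others. The cut-offs are removed by the Lewy--Stampacchia
argument for obstacle problems \cite{KS}.

\tableofcontents

\section{Basic Assumptions}\label{se:basic}

Let $M$ be a compact manifold, $X:M\times\R^m\to TM$ a smooth bundle map of
constant rank with image $E$, and $A$ a smooth vector field. On the Wiener space
$\Omega=\C_0([0,T];\R^m)$, with filtration $(\F_t)$ and Brownian motion $B$,
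consider
\[
 dx_t=X(x_t)\circ dB_t+A(x_t)\,dt,\qquad 0\le t\le T,
\]
started at $x_0$. Let $\I$ be its solution map and $\mu$ the law of $x$. The map
$X$ induces a metric and a metric connection on $E$, and every such pair arises
in this way \cite[Proposition 2.1]{EL}. They define the damped parallel
translation $W_t$ and the Bismut tangent spaces $\HH$, with the damped inner
product of \cite[\S2]{EL}. We identify functions on $\C_{x_0}M$ with functions
on $\Omega$ measurable for $\F^{x_0}=\sigma(x_t:t\le T)$, and write
$\Pi=\E\{\,\cdot\,|\F^{x_0}\}$.

Put $H=L^2([0,T];\R^m)$. Let $\partial$ be the Malliavin derivative,
$\partial^*$ the Skorohod integral and $N=\partial^*\partial$. The space
$\D^{p,\sigma}$, with norm $\|F\|_{p,\sigma}=\|(1+N)^{\sigma/2}F\|_p$, always
refers to $\Omega$, and $\D^\infty$ is the intersection of these spaces. The
unadorned norm is that of $L^2$. Functions may take values in a separable
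Hilbert space. We use Meyer's inequalities, the continuity of $\partial^*$, and
the smoothness of solutions of stochastic differential equations \cite{Nualart}.

Let $P_t$ be the orthogonal projection of $\R^m$ onto $[\ker X(x_t)]^\perp$, a
smooth function of $x_t$. Set $Q_t=1-P_t$ and $z_t=\int_0^tP_s\,dB_s$. Embed $M$
in some $\R^d$. For smooth functions $b$ and $Y$, with $Y(x_t)X(x_t)=P_t$, we
have the It\^o equations
\begin{equation}\label{eq:ito}
 dx_t=X(x_t)\,dz_t+b(x_t)\,dt,\qquad dz_t=Y(x_t)\big(dx_t-b(x_t)\,dt\big).
\end{equation}

We need one geometric fact, \cite[Property 3.1]{EL}. The conditioned derivative
of $\I$ sends $h\in H$ to the vector field
$t\mapsto W_t\int_0^tW_s^{-1}X(x_s)h_s\,ds$, and this identifies
$\{h:Ph=h\}$ isometrically with $\HH$. Thus for $f\in\Cyl$ the $\HH$-form $df$
is represented by
\[
 Df:=\Pi\partial f,\qquad\text{with}\quad |Df|_H=|df|_{\HH^*}.
\]
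The closure of $\Cyl$ for the norm $\|f\|_p+\|Df\|_p$ is denoted by
$\D^{p,1}(\C_{x_0}M)$.

\section{Smooth functionals of the diffusion}\label{se:smooth}

\subsection{Test functions}

Let $\Sm$ be the space of $\F^{x_0}$-measurable elements of $\D^\infty$.

\begin{lemma}\label{le:crude}
The map $\Pi$ is continuous from $\D^\infty$ onto $\Sm$, and $\Cyl$ is dense in
$\Sm$. Moreover $\Pi$ preserves adaptedness, and for square integrable adapted
$g$,
\begin{equation}\label{eq:filter}
 \Pi\int_0^T\langle g_r,dB_r\rangle=\int_0^T\langle P_r\Pi g_r,dB_r\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Take an independent copy $\hat B$ of $B$. On the doubled Wiener space put
\[
 \mathbf B=(B,\hat B),\qquad
 O_t=\begin{pmatrix}P_t&Q_t\\Q_t&P_t\end{pmatrix},\qquad
 \mathcal R\mathbf B=\int_0^\cdot O_t\,d\mathbf B_t .
\]
The map $\mathcal R$ preserves the measure. By \eqref{eq:ito} its first
component $B'$ drives the same solution $x$, so $\mathcal R$ is an involution
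fixing $x$. Write $\hat\E$ for integration over $\hat B$. For a step function
$h$,
\begin{equation}\label{eq:exp}
 \hat\E\exp\Big(i\int\langle h,dB'\rangle\Big)
 =\exp\Big(i\int\langle h,dz\rangle-\frac12\int|Q_th_t|^2dt\Big),
\end{equation}
which is $\F^{x_0}$-measurable. It follows that $\Pi F=\hat\E F(B')$ for all
$F\in L^2$. This gives \eqref{eq:filter} and the statement on adaptedness.

The matrix $c_{s,r}=O_r\,(\partial_sO_r\circ\mathcal R)$ is antisymmetric and
adapted in $r$. For a polynomial $F$ in Wiener integrals of $\mathbf B$,
\[
 \partial_s(F\circ\mathcal R)=(\mathcal X_sF)\circ\mathcal R,\qquad
 \mathcal X_sF:=O_s\partial_sF+\partial^*(c_{s,\cdot}\,\partial_\cdot F).
\]
Indeed this is immediate for a single Wiener integral, and $\mathcal X_s$ obeys
the chain rule by antisymmetry. Now $\partial_sx_r=V_rV_s^{-1}X(x_s)$ for $s<r$,
where $V$ is the derivative of the flow. The process $V\circ\mathcal R$ solves a
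linear equation driven by $\mathbf B$ with coefficients smooth in $x$. So the
supremum over $s,r$ of each Malliavin derivative of $c_{s,r}$ has all moments,
and $\mathcal X$ is continuous on Hilbert space valued $\D^\infty$. By induction
on the number of derivatives, $F\mapsto F\circ\mathcal R$ is continuous on
$\D^\infty$. Hence so is $\Pi$.

Riemann sums in \eqref{eq:ito} are cylindrical and converge in $\D^\infty$. So
the functions \eqref{eq:exp} lie in the closure of $\Cyl$. Trigonometric
polynomials are dense in $\D^\infty$, and the density of $\Cyl$ follows.
\end{proof}

Thus $D=\Pi\partial$ is a continuous derivation from $\Sm$ to $\Sm(H)$. We write
$D^j$ for its iterates, taken componentwise. Like $\partial$ it is local:
$Df=0$ almost everywhere on $\{f=0\}$.

Let $f\in\Sm$ be $\F_t$-measurable and write
$f=\E f+\int_0^t\langle u_r,dB_r\rangle$. Then $u\in\Sm(H)$ and $u_r=P_ru_r$ by
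\eqref{eq:filter}. On $\R^m$-valued functions attached to the time $r$, put
$\nabla_s=P_rD_s$. Applying $\Pi$ to the formula for $\partial_sf$ gives
\begin{equation}\label{eq:Dint}
 D_sf=u_s+\int_s^t\langle\nabla_su_r,dB_r\rangle,\qquad s<t .
\end{equation}
By iteration, if $s_i<t$ is the largest of $s_1,\dots,s_j$, then
\begin{equation}\label{eq:Diter}
 D_{s_1}\cdots D_{s_j}f
 =D_{s_1}\cdots D_{s_{i-1}}\nabla_{s_{i+1}}\cdots\nabla_{s_j}u_{s_i}
 +\int_{s_i}^t\langle\nabla_{s_1}\cdots\nabla_{s_j}u_r,dB_r\rangle .
\end{equation}
If some $s_i$ exceeds $t$ the left side vanishes. When we repeat the It\^o
representation on $u_r$, we regard the earlier time variables as part of the
Hilbert space of values. All identities then hold for almost every value of
these variables.

\subsection{The Ornstein--Uhlenbeck operators}

Let $\A$ be the smallest algebra of real processes which is closed under
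integration against $dz^i$ and $dt$, and contains the smooth functions of $x_t$
and the entries of the solutions of the matrix equations
\begin{equation}\label{eq:lin}
 dU_t=\sum_i\psi_i(x_t)U_t\,dz^i_t+\psi_0(x_t)U_t\,dt,\qquad U_0=1,
\end{equation}
with $\psi_i$ smooth. The transpose of $U^{-1}$ solves an equation of the same
type. For $a\in\A$ we have $a_t\in\Sm$, and $\sup_t|\partial^na_t|$ has all
moments.

\begin{lemma}\label{le:algebra}
If $a\in\A$ then $D_sa_t=\1_{s<t}\sum_la'_l(s)\,a''_l(t)$, a finite sum with
$a'_l\in\A^m$ and $a''_l\in\A$.
\end{lemma}

\begin{proof}
By \eqref{eq:Dint},
$D_s\int_0^t\langle v_r,dz_r\rangle=P_sv_s+\int_s^t\langle D_s(P_rv_r),dz_r\rangle$.
Applied to \eqref{eq:ito}, this gives $D_sx_t=U_tU_s^{-1}X(x_s)$ with $U$ as in
\eqref{eq:lin}. Applied to \eqref{eq:lin}, it shows that $D_sU_t$ solves the
same linear equation with forcing terms of the stated form. Variation of
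constants gives the claim for $U$. The form is preserved by products and by
integration.
\end{proof}

Fix matrices $k_1,k_2$ with entries in $\A$. Define operators on $H$ by
\[
 (\sk h)_s=\int_s^Tk_1(s)k_2(t)h_t\,dt,\qquad \sa=(1+\sk)^*(1+\sk),
\]
and for $f,g\in\Sm$ set
\begin{equation}\label{eq:L}
 \En(f,g)=\E\langle\sa Df,Dg\rangle_H=\langle Lf,g\rangle,\qquad
 Lf=\Pi\partial^*(\sa Df).
\end{equation}
The choice $\sk=0$ gives the operator $L=d^*d$ of \cite{EL}. For Brownian motion
with the Levi-Civita connection, the choice
$k_1(s)k_2(t)=\frac12X(x_s)^*\paral_s\paral_t^{-1}\mathrm{Ric}^\#X(x_t)$ makes
$(1+\sk)D$ the undamped gradient, and $L$ is then the operator of \cite{DR}.

The operator $L$ is continuous on $\Sm$, symmetric and non-negative. So $\En$ is
closable, with the same closure from $\Cyl$ as from $\Sm$. By the chain rule the
closure is a Dirichlet form. We write $-L_p$ for the generator of its semigroup
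on $L^p(\mu)$, $1\le p<\infty$. Each $L_p$ extends $L$.

\section{Cut-off functions}\label{se:cutoff}

Put $z_{st}=z_t-z_s$ and $\Z_{st}=\int_s^tz_{sr}\otimes dz_r$. Define
\[
 \Xi_t=\iint_{0<s<s'<t}\frac{|z_{ss'}|^{40}+|\Z_{ss'}|^{20}}{(s'-s)^{18}}\,ds\,ds',
 \qquad \Xi=\Xi_T,\qquad \Omega^R_t=\{\Xi_t\le R\}.
\]
Every Sobolev norm of $z_{st}$ is $O(|t-s|^{1/2})$, and every Sobolev norm of
$\Z_{st}$ is $O(|t-s|)$. Hence $\Xi\in\Sm$. The events $\Omega^R_t$ belong to
$\F_t\cap\F^{x_0}$ and decrease with $t$. Fix a smooth $\eta$ with values in
$[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
$\chi_R=\eta(\Xi/R)$. Then $\chi_R\to1$ in $\Sm$ as $R\to\infty$, and
$\chi_{2R}=1$ on $\Omega^R_T$.

\begin{proposition}\label{pr:cutoff}
Let $a\in\A$, $j\ge0$ and $R>0$.
\begin{enumerate}
\item[(i)] On $\Omega_t^R$, $D_{s_1}\cdots D_{s_j}a_r$ is bounded by a constant,
uniformly in $s_1,\dots,s_j$ and $r\le t\le T$.
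\item[(ii)] $D^j\Xi$ is bounded on $\Omega^R_T$, in the norm of $H^{\otimes j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Garsia--Rodemich--Rumsey inequality \cite[Appendix A]{FV}, on
$\Omega_t^R$ the pair $(z,\Z)$ is a $\frac25$-H\"older rough path on $[0,t]$
with norm bounded in terms of $R$. We use the standard estimates for controlled
paths \cite[Chapters 4, 7 and 8]{FH}. Products, smooth functions and rough
integrals of controlled paths are controlled, and so are solutions of equations
with bounded smooth or linear coefficients. The bounds depend only on the norms
of the data. For a controlled path $a$ with Gubinelli derivative $a'$,
\[
 \int_s^{s'}a\,dz=a_sz_{ss'}+a'_s\Z_{ss'}+O(|s'-s|^{6/5}).
\]
For adapted integrands the rough and It\^o integrals agree, since the second
level terms in the Riemann sums are martingale sums tending to zero in
probability. So every $a\in\A$ is controlled on $\Omega^R_t$, with a
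deterministic bound. With Lemma \ref{le:algebra} this proves (i).

For (ii) fix $s<t$ and put $\delta=t-s$. On $\Omega_T^R$, for $a,\tilde a\in\A$,
\begin{equation}\label{eq:incr}
 \Big|\int_s^ta\,dz\Big|\le C(|z_{st}|+\delta^{4/5})\le C\delta^{2/5},\qquad
 \Big|\int_s^t\Big(\int_s^ra\,dz^k\Big)\tilde a_r\,dz^l_r\Big|
 \le C(|\Z_{st}|+\delta^{6/5}).
\end{equation}
Compute the derivatives of $z_{st}$ and $\Z_{st}$ at times $s_1,\dots,s_j<t$ by
\eqref{eq:Diter} and Lemma \ref{le:algebra}. They are always bounded, by (i).

Suppose no $s_i$ lies in $(s,t)$. Then the two derivatives are sums of bounded
multiples of the first and second expressions in \eqref{eq:incr}, respectively.
Suppose exactly one $s_i$ lies in $(s,t)$. In the derivative of $\Z_{st}$, every
term coming from the first part of \eqref{eq:Diter} has as a factor $z_{ss_i}$,
or a derivative of it at times before $s$. The second part is a sum of bounded
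multiples of integrals $\int_{s_i}^ta\,dz$. So this derivative is
$O(\delta^{2/5})$.

The set where $l$ of the times lie in $(s,t)$ has measure $O(\delta^l)$. Hence
\[
 |D^jz_{st}|\le C(|z_{st}|+\delta^{1/2}),\qquad
 |D^j\Z_{st}|\le C(|\Z_{st}|+\delta^{9/10}).
\]
By the Leibniz rule, $D^j(|z_{st}|^{40}+|\Z_{st}|^{20})$ has norm at most
$C(|z_{st}|^{40}+|\Z_{st}|^{20}+\delta^{18})$. Therefore
$|D^j\Xi|\le C(\Xi+1)$.
\end{proof}

Let $\M_R$ be the set of $c\in\Sm$ which vanish off $\Omega_T^R$ and have
$D^jc$ bounded for every $j\ge0$. Here $c$ may be scalar, or may take values in
the Hilbert--Schmidt operators between two Hilbert spaces. By the proposition,
$\chi_R$, $\chi_R(\sa-1)$ and $\sa D\chi_R$ belong to $\M_R$. On $\Omega_T^R$ the
Volterra operator $\sk$ has a bounded kernel, so $\sa$ and $\sa^{-1}$ are
bounded there.

\section{Conditional expectation on Sobolev spaces}\label{se:cond}

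Fix $R$ and write $\Omega_t=\Omega_t^R$. For $\lambda\ge1$ put
\[
 \phi(t)=\lambda^{-1}e^{-\lambda(T-t)}\le\lambda^{-1},\qquad
 \Phi(t)=\int_0^t\phi(s)\,ds\le\lambda^{-1}\phi(t).
\]
A subscript $\phi$ on a norm means that each derivative variable is integrated
against $\phi(s)\,ds$. Set $N_\phi=\partial^*\phi\,\partial$ and
$\Lambda=1+N_\phi$. The operator $N_\phi$ multiplies the $l$-th chaos kernel by
$\phi(t_1)+\dots+\phi(t_l)$. So $\Lambda$ commutes with $1+N$, we have
$\Lambda\le1+N$, and the two are comparable for each fixed $\lambda$.
\emph{The constants in this section do not depend on $\lambda$.} By Proposition
\ref{pr:cutoff},
\begin{equation}\label{eq:DP}
 |D^lP_r|_\phi\le C\,\Phi(r)^{l/2}\qquad\text{on }\Omega_r .
\end{equation}

\subsection{Three lemmas}

For a fixed integer $n$ and $\eps>0$, write
\[
 [v]^2=\sum_{j=0}^n\eps^j|D^jv|_\phi^2,\qquad
 [v]_\nabla^2=\sum_{j=0}^n\eps^j|\nabla^jv|_\phi^2 .
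\]

\begin{lemma}\label{le:point}
Let $v\in\Sm(\R^m)$ be $\F_r$-measurable and let $\eps\Phi(r)\le1$. On
$\Omega_r$,
\[
 [P_rv]_\nabla^2\le(1+C\eps\Phi(r))\,[v]^2 .
\]
If $v=P_rv$ then also $[v]_\nabla^2\ge(1-C\eps\Phi(r))\,[v]^2$.
\end{lemma}

\begin{proof}
Drop the subscript $r$ and expand $\nabla^jPv=(PD)^jPv$ by the Leibniz rule.
Since $P(DP)P=0$, a term in which exactly one derivative falls on a projection
either vanishes or has the form $P(DP)QD^{j-1}v$. So by \eqref{eq:DP},
\begin{equation}\label{eq:leib}
 |\nabla^jPv-PD^jv|_\phi\le C\Phi^{1/2}|QD^{j-1}v|_\phi
 +C\sum_{l=2}^j\Phi^{l/2}|D^{j-l}v|_\phi .
\end{equation}
Put $\alpha^2=\sum_j\eps^j|PD^jv|^2_\phi$, $\beta^2=\sum_j\eps^j|QD^jv|_\phi^2$
and $\tau^2=\eps\Phi$. Then $[v]^2=\alpha^2+\beta^2$ and
\[
 \big|[Pv]_\nabla-\alpha\big|\le C\tau\beta+C\tau^2[v].
\]
The first claim follows from $\alpha+C\tau\beta\le(1+C^2\tau^2)^{1/2}[v]$. If
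$Qv=0$, differentiating this identity gives $\beta\le C\tau[v]$. Then
$\alpha\ge(1-C\tau^2)[v]$, and the second claim follows.
\end{proof}

\begin{lemma}\label{le:low}
Let $K\ge1$ and let $G$ lie in the spectral subspace $\{\Lambda\le K\}$. Then
\begin{enumerate}
\item[(i)] $\|\1_{\Omega_T}D^n\Pi G\|_\phi\le C_nK^{n/2}\|G\|$ for every $n$;
\item[(ii)] $\|\1_{\Omega_T}(D\Pi G-P\Pi\partial G)\|_\phi\le C(K/\lambda)^{1/2}\|G\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Such a $G$ has a finite chaos expansion. Consider any $\F_t$-measurable $G$ with
a finite expansion. Write $G=\E G+\int_0^t\langle g_r,dB_r\rangle$ and
$v_r=\Pi g_r$. By \eqref{eq:filter} the integrand of $\Pi G$ is $u_r=P_rv_r$.

(i) Take $\eps=1/K$ and put $e_t(G)=\E\,\1_{\Omega_t}[\Pi G]^2$. On $\Omega_t$ we
may insert $\1_{\Omega_{s_i}}$ and $\1_{\Omega_r}$ in the two terms of
\eqref{eq:Diter}. The It\^o isometry then gives
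\[
 e_t(G)\le|\E G|^2+\int_0^t\E\,\1_{\Omega_r}\Big([u_r]_\nabla^2
 +\phi(r)\sum_{1\le i\le j\le n}\eps^j|D^{i-1}\nabla^{j-i}u_r|^2_\phi\Big)dr .
\]
The last sum is at most $C\eps[v_r]^2$. So by Lemma \ref{le:point},
\[
 e_t(G)\le|\E G|^2+\int_0^t\big(1+C\eps\phi(r)\big)\,e_r(g_r)\,dr .
\]
Iterate this; the iteration terminates. The expectations of the successive
integrands are the chaos kernels of $G$, and so
$e_T(G)\le\langle G,e^{C\eps N_\phi}G\rangle\le e^C\|G\|^2$.

(ii) Put $J_sG=D_s\Pi G-P_s\Pi\partial_sG$. By \eqref{eq:filter} and
\eqref{eq:Dint},
\[
 J_sG=\int_s^t\big\langle P_rJ_sg_r+P_r(D_sP_r)Q_rv_r,\,dB_r\big\rangle .
\]
For any $\eps>0$, the Cauchy--Schwarz inequality gives
\[
 |P_rv_r|^2+\eps\big(|Jg_r|_\phi+C\Phi(r)^{1/2}|Q_rv_r|\big)^2
 \le\big(1+C^2\eps\Phi(r)\big)\big(|v_r|^2+\eps|Jg_r|_\phi^2\big).
\]
So the same iteration, now for $\E\,\1_{\Omega_t}(|\Pi G|^2+\eps|JG|_\phi^2)$,
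yields
$\eps\|\1_{\Omega_T}JG\|_\phi^2\le\langle G,e^{C\eps N_\phi/\lambda}G\rangle$.
Take $\eps=\lambda/K$.
\end{proof}

\begin{lemma}\label{le:high}
Let $n\ge0$ be an integer, and let $\lambda$ be sufficiently large in terms of
$n$ and $R$. If $f\in\Sm$ vanishes off $\Omega_T$, then
\begin{enumerate}
\item[(i)] $\|\partial f-Df\|_\phi\le C\lambda^{-1/2}\|Df\|_\phi$;
\item[(ii)] $\|(K+N_\phi)^{n/2}f\|^2\le C\sum_{j=0}^{n+1}K^{n-j}\|D^jf\|_\phi^2$
for all $K\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $f$ is $\F_t$-measurable and vanishes off $\Omega_t$. By locality its
integrand $u_r=\E\{\partial_rf|\F_r\}$ vanishes off $\Omega_r$, and so do the
derivatives of $u_r$. The hypothesis therefore passes to all the iterated
integrands $u^{(l)}(t_1,\dots,t_l)$, $t_1>\dots>t_l$. From \eqref{eq:Diter},
keeping only the term $i=j$ of the first kind,
\begin{equation}\label{eq:lower}
 \|D^jf\|_\phi^2\ge\int_0^t\Big(\|\nabla^ju_r\|_\phi^2
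 +\phi(r)\|D^{j-1}u_r\|_\phi^2\Big)dr,\qquad j\ge1 .
\end{equation}

(i) We have $Q_rDu_r=(DP_r)u_r$. So \eqref{eq:DP} and \eqref{eq:lower} give
\[
 \|Df\|_\phi^2\ge\int_0^t\Big((1-C/\lambda)\,\phi(r)\|u_r\|^2+\|Du_r\|_\phi^2\Big)dr .
\]
By iteration,
\[
 \|Df\|^2_\phi\ge(1-C/\lambda)\sum_{l\ge1}\int\phi(t_l)\|u^{(l)}\|^2
 =(1-C/\lambda)\|\partial f\|_\phi^2 .
\]
Since $Df$ is an orthogonal projection of $\partial f$, this proves (i).

(ii) For $\Sigma\ge1$ put $\eps=2^{n+1}/\Sigma$ and
\[
 \mathcal B(f,\Sigma)=\Sigma^n\sum_{j=0}^{n+1}\eps^j\|D^jf\|_\phi^2 .
\]
Write $\theta=\phi(r)/\Sigma\le1$ and $b_j=\eps^j\|D^ju_r\|_\phi^2$. For large
$\lambda$ the quantity $C\eps\Phi(r)$ in Lemma \ref{le:point}, applied with
$n+1$, is at most $\theta/2$. So by \eqref{eq:lower},
\[
 \Sigma^{-n}\mathcal B(f,\Sigma)\ge|\E f|^2+\int_0^t\Big((1-\theta/2)\sum_{j\le n+1}b_j
 +2^{n+1}\theta\sum_{j\le n}b_j\Big)dr .
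\]
Now $1-\theta/2\ge(1+\theta)^{-1}$ and $1-\theta/2+2^{n+1}\theta\ge(1+\theta)^n$.
The integrand is therefore at least $\sum_{j\le n+1}(1+\theta)^{n-j}b_j$, which
means that
\[
 \mathcal B(f,\Sigma)\ge\Sigma^n|\E f|^2+\int_0^t\mathcal B\big(u_r,\Sigma+\phi(r)\big)\,dr .
\]
Iterating from $\Sigma=K$ gives $\mathcal B(f,K)\ge\|(K+N_\phi)^{n/2}f\|^2$.
\end{proof}

\subsection{Boundedness and approximate commutation}

For $\sigma>0$ and $\kappa\ge1$ set
\begin{equation}\label{eq:theta}
 \Theta=\vartheta(\Lambda),\qquad
 \vartheta(\xi)=\Big(\frac{\xi}{1+\xi/\kappa}\Big)^{\sigma/2}.
\end{equation}
This operator is bounded and invertible, and it increases to
$\Lambda^{\sigma/2}$ as $\kappa\to\infty$.

\begin{theorem}\label{th:commute}
Let $c\in\M_R$ and $S=c\Pi$.
\begin{enumerate}
\item[(a)] $S$ is bounded on $\D^{2,\sigma}$ for every real $\sigma$.
\item[(b)] Fix $\sigma>0$. For all large $\lambda$, the operators
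$\Theta^{\pm1}S\Theta^{\mp1}-S$ have norm at most $C\lambda^{-1/6}$ on $L^2$ and
on $\D^{2,1}$, uniformly in $\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $E_j$ and $E'_j$, $j\ge0$, be the spectral projections of $\Lambda$ and of
$1+N$ on $[2^j,2^{j+1})$. Take $G=E_{j'}G$ and $K=2^{j'+1}$. By Lemma
\ref{le:low}(i) and the Leibniz rule, $\|D^lSG\|_\phi\le C_lK^{l/2}\|G\|$. Lemma
\ref{le:high}(ii) then gives $\|\Lambda^nSG\|\le C_nK^n\|G\|$ for large
$\lambda$. The same holds for $S^*=c^*\Pi$. Hence
\begin{equation}\label{eq:decay}
 \|E_jSE_{j'}\|\le C_n2^{-n|j-j'|}.
\end{equation}
Using one fixed $\lambda$ for each $n$, Schur's test gives (a). In turn (a)
implies, for every $n$,
\begin{equation}\label{eq:decay2}
 \|E'_iSE'_{i'}\|\le C_n2^{-n|i-i'|}.
\end{equation}

For (b), define
\[
 \Delta_cG:=\partial SG-cP\Pi\partial G
 =(\partial-D)SG+(Dc)\,\Pi G+c\,(D\Pi G-P\Pi\partial G).
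\]
Estimate the three terms by Lemma \ref{le:high}(i), the bound
$\phi\le\lambda^{-1}$, and Lemma \ref{le:low}(ii). This gives
$\|\Delta_cG\|_\phi\le C\lambda^{-1/2}2^{j'/2}\|G\|$. For $F=E_jF$,
\[
 \langle[\Lambda,S]G,F\rangle
 =\langle\Delta_cG,\partial F\rangle_\phi-\langle\partial G,\Delta_{c^*}F\rangle_\phi ,
\]
and so $\|E_j[\Lambda,S]E_{j'}\|\le C\lambda^{-1/2}2^{(j+j')/2}$. Since
\[
 [\log\Theta,S]=\frac\sigma2\int_0^\kappa(\Lambda+r)^{-1}[\Lambda,S](\Lambda+r)^{-1}dr ,
\]
we obtain $\|E_j[\log\Theta,S]E_{j'}\|\le C\lambda^{-1/2}$. Now write
\[
 Z:=\Theta^{\pm1}S\Theta^{\mp1}-S
 =\pm\int_0^1\Theta^{\pm r}[\log\Theta,S]\Theta^{\mp r}dr .
\]
We have $1\le\vartheta(\xi)/\vartheta(\xi')\le(\xi/\xi')^{\sigma/2}$ for
$\xi\ge\xi'$. Together with \eqref{eq:decay} and \eqref{eq:decay2} this shows
\[
 \|E'_iE_j\,Z\,E_{j'}E'_{i'}\|\le C\,2^{\sigma|j-j'|/2}
 \min\big\{\lambda^{-1/2},\,2^{-n|j-j'|},\,2^{-n|i-i'|}\big\}.
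\]
Take $n\ge3(1+\sigma/2)$ and bound the minimum by the geometric mean. The result
is at most $C\lambda^{-1/6}2^{-|j-j'|-|i-i'|}$. Schur's test applies, with or
without the extra factor $2^{|i-i'|/2}$ needed for $\D^{2,1}$.
\end{proof}

\subsection{Extension to $L^p$}

\begin{lemma}\label{le:interp}
Let $-\mathcal G$ generate a symmetric Markov semigroup on a probability space.
Let $S$ be bounded from $L^r$ of that space to $L^r(\Omega)$ for all
$1<r<\infty$, and suppose $S\Dom(\mathcal G^n)\subset\D^{2,2n}$ for all $n$. Then
$S(1+\mathcal G)^{-\sigma/2}$ is bounded from $L^p$ to $\D^{p,\sigma}$ for
$1<p<\infty$ and $\sigma\ge0$.
\end{lemma}

\begin{proof}
By the closed graph theorem and interpolation between Hilbert spaces,
$S_\zeta=(1+N)^{n\zeta}S(1+\mathcal G)^{-n\zeta}$ is a bounded analytic family
on $L^2$ in the strip $0\le\operatorname{Re}\zeta\le1$. The imaginary powers of
$1+\mathcal G$ and $1+N$ are bounded on $L^r$, with norms growing at most
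exponentially \cite{Cowling}. So the same is true of $S_\zeta$ on
$\operatorname{Re}\zeta=0$. Put $\theta=\sigma/2n$. For large $n$ the equation
$1/p=(1-\theta)/r+\theta/2$ has a solution $r\in(1,\infty)$. By Stein's
interpolation theorem \cite{Stein}, $S_\theta$ is bounded on $L^p$.
\end{proof}

\begin{corollary}\label{co:Lp}
If $c\in\M_R$ then $c\Pi$ is bounded on $\D^{p,\sigma}$ for $1<p<\infty$ and
$\sigma\ge0$.
\end{corollary}

\begin{proof}
Apply the lemma with $\mathcal G=N$, using Theorem \ref{th:commute}(a).
\end{proof}

\section{Interior regularity for $L$}\label{se:reg}

By Lemma \ref{le:high}(i) for one fixed $\lambda$, and the bound on $\sa^{-1}$,
\begin{equation}\label{eq:coercive}
 \|f\|_{2,1}^2\le C_R\big(\En(f,f)+\|f\|^2\big)
\end{equation}
for $f\in\Sm$ vanishing off $\Omega^R_T$. Multiplication by $\chi_R$ is
continuous for the form norm, so $\chi_Ru\in\D^{2,1}$ for all $u\in\Dom\En$.
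Conversely, let $f\in\D^{2,1}$ be $\F^{x_0}$-measurable and vanish off
$\Omega_T^R$. If $G_j\in\D^\infty$ tend to $f$ in $\D^{2,1}$, then so do the
functions $\chi_{2R}\Pi G_j\in\Sm$. Hence $f\in\Dom\En$, and \eqref{eq:coercive}
holds for $f$. Write $u\in\D^{2,\sigma}_{\rm loc}$ if $\chi_Ru\in\D^{2,\sigma}$
for all $R$.

\begin{proposition}\label{pr:reg}
Let $\sigma\ge1$. If $u\in\Dom L_2\cap\D^{2,\sigma}_{\rm loc}$ and
$L_2u\in\D^{2,\sigma-1}_{\rm loc}$, then $u\in\D^{2,\sigma+1}_{\rm loc}$.
\end{proposition}

\begin{proof}
Put $y=\chi_Ru$ and $u'=\chi_{2R}u$. The Leibniz rule gives
$\En(y,f)=\langle g,f\rangle$ for $f\in\Sm$, where
\[
 g=\chi_RL_2u-\langle\sa D\chi_R,\Pi\partial u'\rangle_H+\partial^*(u'\,\sa D\chi_R).
\]
By Theorem \ref{th:commute}(a), $g\in\D^{2,\sigma-1}$. Set $S=\chi_{2R}\Pi$ and
$\mathbf S=\chi_{4R}\sa\Pi$. Theorem \ref{th:commute} applies to $S$, and to
$\mathbf S$ on writing $\sa=1+(\sa-1)$. We have $Sy=y$ and
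\begin{equation}\label{eq:weakeq}
 \langle\mathbf S\partial y,\partial Sv\rangle=\langle g,Sv\rangle,\qquad v\in\D^{2,1}.
\end{equation}

Take $\Theta$ as in \eqref{eq:theta}, and put $w=\Theta y$ and $v=\Theta w$.
Below, $o(1)$ denotes a quantity tending to zero as $\lambda\to\infty$,
uniformly in $\kappa$. We have $\partial\Theta=\tilde\Theta\partial$, where
$\tilde\Theta$ acts on the component at time $s$ as
$\vartheta(\Lambda+\phi(s))$. Since $\phi\le\lambda^{-1}$, we have
$\|\tilde\Theta\Theta^{-1}-1\|=o(1)$. The left side of \eqref{eq:weakeq} equals
\[
 \big\langle\tilde\Theta\mathbf S\tilde\Theta^{-1}\partial w,\ \partial\,\Theta^{-1}S\Theta w\big\rangle .
\]
Note that $w=\Theta S\Theta^{-1}w$. So Theorem \ref{th:commute}(b) gives
\[
 \|\tilde\Theta\mathbf S\tilde\Theta^{-1}-\mathbf S\|=o(1),\qquad
 \|\Theta^{-1}S\Theta w-Sw\|_{2,1}+\|w-Sw\|_{2,1}=o(1)\|w\|_{2,1}.
\]
The left side of \eqref{eq:weakeq} therefore differs from
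$\langle\mathbf S\partial Sw,\partial Sw\rangle=\En(Sw,Sw)$ by
$o(1)\|w\|_{2,1}^2$. Apply \eqref{eq:coercive} to $Sw$, and fix $\lambda$ large
enough to absorb the errors. Since $\Theta\le(1+N)^{\sigma/2}$ and $S$ is
bounded on $\D^{2,1-\sigma}$,
\[
 \|w\|_{2,1}^2\le C\big(|\langle g,S\Theta w\rangle|+\|w\|^2\big)
 \le C\big(\|g\|_{2,\sigma-1}\|w\|_{2,1}+\|y\|_{2,\sigma}^2\big).
\]
So $\|\Theta y\|_{2,1}$ is bounded uniformly in $\kappa$. Letting
$\kappa\to\infty$ gives $\Lambda^{\sigma/2}y\in\D^{2,1}$, that is,
$y\in\D^{2,\sigma+1}$.
\end{proof}

We obtain the following local form of Meyer's inequalities.

\begin{theorem}\label{th:meyer}
For $1<p<\infty$, $\sigma\ge0$ and $R>0$, the operator
$\chi_R(1+L_p)^{-\sigma/2}$ is bounded from $L^p(\mu)$ to $\D^{p,\sigma}$.
\end{theorem}

\begin{proof}
Start from $\Dom\En\subset\D^{2,1}_{\rm loc}$ and apply Proposition \ref{pr:reg}
repeatedly. By induction on $n$ this gives
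$\Dom(L_2^n)\subset\D^{2,2n}_{\rm loc}$. Now use Lemma \ref{le:interp} with
$\mathcal G=L_2$ and $S=\chi_R$.
\end{proof}

\section{On the uniqueness of the generator}\label{se:core}

We first construct approximate solutions which vanish off $\Omega_T^R$.

\begin{lemma}\label{le:obstacle}
Let $g$ be measurable on $\C_{x_0}M$ with $0\le g\le1$, and let $R>0$. There is
a function $\nu$ with $0\le\nu\le|1-(1+L)\chi_R|$ such that
$v=(1+L_2)^{-1}(g-\nu)$ satisfies $0\le v\le\chi_R$.
\end{lemma}

\begin{proof}
Put $\rho=(g-(1+L)\chi_R)^+\le|1-(1+L)\chi_R|$. Let
$\theta_\eps(y)=\min(1,y^+/\eps)$, let $\beta_\eps(y)=\int_0^y\theta_\eps$, and
let $\En_1=\En+\langle\cdot,\cdot\rangle$. The convex coercive functional
\[
 v\mapsto\tfrac12\En_1(v,v)-\langle g,v\rangle+\E[\rho\,\beta_\eps(v-\chi_R)]
\]
has a minimiser $v_\eps\in\Dom\En$. It satisfies $(1+L_2)v_\eps=g-\nu_\eps$,
where $\nu_\eps=\rho\,\theta_\eps(v_\eps-\chi_R)$.

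For a Dirichlet form, $\En_1(y,y^+)\le0$ implies $y^+=0$. Take $y=-v_\eps$.
Where $y>0$ we have $\nu_\eps=0$, so $\En_1(y,y^+)=-\langle g,y^+\rangle\le0$.
Next take $y=v_\eps-\chi_R-\eps$. Where $y>0$ we have $\nu_\eps=\rho$, so
\[
 \En_1(y,y^+)=\langle g-\rho-(1+L)\chi_R-\eps,\,y^+\rangle\le0 .
\]
Hence $0\le v_\eps\le\chi_R+\eps$. Let $\nu$ be a weak limit point of
$\nu_\eps$ in $L^2$ as $\eps\to0$.
\end{proof}

\begin{theorem}\label{th:core}
Let $L$ be any of the operators \eqref{eq:L}. For every $1\le p<\infty$, the
space $\Cyl$ is a core for $L_p$. In particular $L$ is essentially self-adjoint
on $\Cyl$, and it is Markov unique.
\end{theorem}

\begin{proof}
We must show that $(1+L)\Cyl$ is dense in $L^p(\mu)$, and it is enough to treat
$p>1$. Let $\bar L\subset L_p$ be the closure of $L|_{\Cyl}$ in $L^p$. The range
of $1+\bar L$ is closed. By Lemma \ref{le:crude}, $\Sm\subset\Dom\bar L$.

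Take $g$, $\nu$ and $v$ as in Lemma \ref{le:obstacle}. Since $g-\nu\in L^p$, we
have $v\in\Dom L_p$. Since $v$ vanishes off $\Omega_T^R$, Theorem \ref{th:meyer}
gives $v=\chi_{2R}v\in\D^{p,2}$. Choose $G_j\in\D^\infty$ tending to $v$ in
$\D^{p,2}$, and put $f_j=\chi_{2R}\Pi G_j\in\Sm$. By Corollary \ref{co:Lp},
$f_j\to v$ in $\D^{p,2}$, and
\[
 Lf_j=\Pi\partial^*\big(\chi_{4R}\,\sa\,\Pi\partial f_j\big)
\]
converges in $L^p$. So $v\in\Dom\bar L$, and $g-\nu$ lies in the range of
$1+\bar L$.

As $R\to\infty$ we have $\chi_R\to1$ in $\Sm$, and so
$\|\nu\|_p\le\|1-(1+L)\chi_R\|_p\to0$. The range therefore contains every $g$
with $0\le g\le1$. These functions span a dense subspace of $L^p(\mu)$.
\end{proof}

\section{Weak differentiability and the uniqueness of $d$}

Take $\sk=0$, $1<p<\infty$ and $1/p+1/q=1$. The largest weak Sobolev space in
\cite[\S6.1]{EL} is ${}^0W^{p,1}$. It consists of those $f\in L^p(\mu)$ for which
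there is a $\psi=P\psi\in L^p(\mu;H)$ with
\begin{equation}\label{eq:weak}
 \E\big[f\,\partial^*(g\,Dk)\big]=\E\langle\psi,g\,Dk\rangle_H,\qquad g,k\in\Cyl .
\end{equation}
The weak derivative $\psi$ is unique, because differentials of cylindrical
functions separate tangent vectors. The space $W^{p,1}$ of \cite{EL} lies
between $\D^{p,1}(\C_{x_0}M)$ and ${}^0W^{p,1}$.

\begin{theorem}\label{th:weak}
For $1<p<\infty$ we have ${}^0W^{p,1}=\D^{p,1}(\C_{x_0}M)$.
\end{theorem}

\begin{proof}
Let $f\in{}^0W^{p,1}$. By Lemma \ref{le:crude}, \eqref{eq:weak} holds for
$g,k\in\Sm$. It follows that $f_R=\chi_Rf$ has weak derivative
$\psi_R=\chi_R\psi+fD\chi_R$. This vanishes off $\Omega_T^R$. So for $k\in\Cyl$,
by Theorem \ref{th:meyer},
\[
 |\E[f_R(1+L)k]|=\big|\E[f_Rk]+\E\langle\psi_R,Dk\rangle_H\big|
 \le C\|\chi_{2R}k\|_{q,1}\le C\|(1+L_q)^{1/2}k\|_q .
\]
By Theorem \ref{th:core} the inequality between the outer terms extends to
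$\Dom L_q$. Thus $|\E[f_Rv]|\le C\|(1+L_q)^{-1/2}v\|_q$ for all $v\in L^q(\mu)$,
and $f_R$ lies in $(1+L_p)^{-1/2}L^p(\mu)$. Theorem \ref{th:meyer} now gives
$f_R=\chi_{2R}f_R\in\D^{p,1}$. By Corollary \ref{co:Lp}, $f_R$ is a limit in
$\D^{p,1}$ of functions $\chi_{2R}\Pi G_j\in\Sm$, and hence of cylindrical
functions. So $f_R\in\D^{p,1}(\C_{x_0}M)$, with $Df_R=\psi_R$.

Let $\theta:\R\to\R$ be smooth and bounded, with $|\theta'|\le1$ and
$\theta(0)=0$. Then $\chi_R\theta(f)=\chi_R\theta(f_{2R})$ belongs to
$\D^{p,1}(\C_{x_0}M)$, with derivative $\chi_R\theta'(f)\psi+\theta(f)D\chi_R$.
Letting $R\to\infty$ shows that $\theta(f)\in\D^{p,1}(\C_{x_0}M)$, with
derivative $\theta'(f)\psi$. Finally let $\theta$ agree with the identity on
larger and larger intervals.
\end{proof}

\begin{corollary}
Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] Every $\F^{x_0}$-measurable element of $\D^{p,1}$ lies in
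$\D^{p,1}(\C_{x_0}M)$. Under Condition $(M_0)$,
$\I^*[\D^{p,1}(\C_{x_0}M)]=\D^{p,1}_{\F^{x_0}}$.
\item[(ii)] The closure of $d$ in $L^p$ is the same for every initial domain
between $\Cyl$ and $BC^1$.
\end{enumerate}
\end{corollary}

\begin{proof}
A function $f$ as in (i) has weak derivative $P\Pi\partial f$. Under $(M_0)$ the
map $\I^*$ sends $\D^{p,1}(\C_{x_0}M)$ into $\D^{p,1}$ by
\cite[Corollary 4.3]{EL}. If $f$ is $BC^1$, that is, Fr\'echet $C^1$ and bounded
together with its differential, then $f\circ\I\in\D^{p,1}$ with derivative
$df\circ T\I$ \cite[\S4]{EL}. Its weak derivative is $df|_{\HH}$, and (ii)
follows.
\end{proof}

\section{Special case: metric adjoint connection}

Condition $(M)$ of \cite{EL} asks that the adjoint connection be metric for some
Riemannian metric on $M$. It holds for Brownian motion with the Levi-Civita
connection. It implies that $W_t$ and $W_t^{-1}$ are bounded
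\cite[Proposition 2.2]{EL}.

\begin{theorem}\label{th:global}
Under Condition $(M)$, the conditional expectation $\Pi$ is bounded on
$\D^{2,1}$.
\end{theorem}

\begin{proof}
Since $D_sx_t=W_tW_s^{-1}X(x_s)$, the derivative $D_sP_t$ is bounded on all of
$\Omega$. So the proof of Lemma \ref{le:high}(i) needs no support condition. We
fix a large $\lambda$, allow constants to depend on it, and obtain
\begin{equation}\label{eq:global1}
 \|\partial f\|\le C\|Df\|,\qquad f\in\Sm .
\end{equation}

Next we estimate second derivatives. Regard $W_t$ as a map into $\R^d$. It
solves a linear equation of the form \eqref{eq:lin}. For $t\ge s$, $D_sW_t$
solves the same equation with bounded forcing coefficients and a bounded initial
value. Let $\pi_t$ be the orthogonal projection onto $T_{x_t}M$, and write
$D_sW_t=W_tm_t+(D_s\pi_t)W_t$. The last term is a bounded It\^o process with
bounded coefficients. So $W_tm_t$ also solves the linear equation with bounded
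forcing. By It\^o's formula and the bound on $W_t^{-1}$, the process $m$ has
bounded coefficients, and hence Gaussian tails. It follows that
$\E\exp(\delta|D_{s'}D_sP_t|^2)\le C$ for some $\delta>0$, uniformly in
$s,s',t$. The entropy inequality, Gross's logarithmic Sobolev inequality on
$\Omega$, and \eqref{eq:global1} now give
\[
 \|(D^2P_r)Q_rv\|\le C\|Q_rv\|_{2,1}\le C\big(\|v\|+\|Q_rDv\|\big).
\]

The block $P(D^2P)P$ is bounded, as one sees by differentiating $P^2=P$ twice.
So \eqref{eq:leib} holds for $j\le2$ on all of $\Omega$, with $L^2$ norms in
place of pointwise ones. This is all that the proof of Lemma \ref{le:low}(i)
uses when $n\le2$. That estimate therefore holds for $n\le2$ without the factor
$\1_{\Omega_T}$.

Let $G$ be a finite sum of blocks $G_j=E_jG$. By \eqref{eq:global1}, applied to
$D\Pi G_j$, we get $\|\partial^*D\Pi G_j\|\le C2^j\|G_j\|$. So for $j\le j'$,
\[
 |\langle D\Pi G_j,D\Pi G_{j'}\rangle|
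 =|\langle\partial^*D\Pi G_j,\Pi G_{j'}\rangle|
 \le C\,2^{-(j'-j)/2}\,\|G_j\|_{2,1}\|G_{j'}\|_{2,1}.
\]
Summing gives $\|D\Pi G\|\le C\|G\|_{2,1}$, and \eqref{eq:global1} completes the
proof.
\end{proof}

\begin{remark}
Without Condition $(M)$ we have proved only the local bounds of Corollary
\ref{co:Lp} for $\Pi$. These suffice for Theorems \ref{th:core} and
\ref{th:weak}. We make no claim about global Meyer inequalities or about loop
spaces.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Acosta} E. Acosta, On the essential selfadjointness of Dirichlet
operators on group-valued path space, \emph{Proc. Amer. Math. Soc.} 122 (1994),
581--590.
\bibitem{Aida93} S. Aida, On the Ornstein--Uhlenbeck operators on
Wiener--Riemannian manifolds, \emph{J. Funct. Anal.} 116 (1993).
\bibitem{Aida95} S. Aida, Sobolev spaces over loop groups, \emph{J. Funct.
Anal.} 127 (1995).
\bibitem{Aida04} S. Aida, Weak Poincar\'e inequalities on domains defined by
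Brownian rough paths, \emph{Ann. Probab.} 32 (2004).
\bibitem{Cowling} M. Cowling, Harmonic analysis on semigroups, \emph{Ann. of
Math.} 117 (1983), 267--283.
\bibitem{CM} A. B. Cruzeiro and P. Malliavin, Renormalized differential geometry
on path space: structural equation, curvature, \emph{J. Funct. Anal.} 139
(1996), 119--181.
\bibitem{DR} B. K. Driver and M. R\"ockner, Construction of diffusions on path
and loop spaces of compact Riemannian manifolds, \emph{C. R. Acad. Sci. Paris
S\'er. I} 315 (1992), 603--608.
\bibitem{Eberle} A. Eberle, \emph{Uniqueness and non-uniqueness of semigroups
generated by singular diffusion operators}, Lecture Notes in Math. 1718,
Springer, 1999.
\bibitem{ELL} K. D. Elworthy, Y. Le Jan and X.-M. Li, \emph{On the geometry of
diffusion operators and stochastic flows}, Lecture Notes in Math. 1720,
Springer, 1999.
\bibitem{EL} K. D. Elworthy and X.-M. Li, It\^o maps and analysis on path
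spaces, \emph{Math. Z.} 257 (2007); arXiv:math/0605089.
\bibitem{EL2} K. D. Elworthy and X.-M. Li, Intertwining and the Markov
uniqueness problem on path spaces, arXiv:1911.10969.
\bibitem{FH} P. K. Friz and M. Hairer, \emph{A course on rough paths}, 2nd ed.,
Springer, 2020.
\bibitem{FV} P. K. Friz and N. B. Victoir, \emph{Multidimensional stochastic
processes as rough paths}, Cambridge University Press, 2010.
\bibitem{Inahama} Y. Inahama, Short time kernel asymptotics for rough
differential equation driven by fractional Brownian motion, arXiv:1403.3181.
\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An introduction to
variational inequalities and their applications}, Academic Press, 1980.
\bibitem{Nualart} D. Nualart, \emph{The Malliavin calculus and related topics},
2nd ed., Springer, 2006.
\bibitem{Stein} E. M. Stein, Interpolation of linear operators, \emph{Trans.
Amer. Math. Soc.} 83 (1956), 482--492.
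\end{thebibliography}

\end{document}
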